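\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem*{Remarks}{Remarks}
\newcommand{\R}{\mathbb{R}}
\newcommand{\MZ}{\mathcal{M}_1(\mathcal{Z})}
\newcommand{\eps}{\varepsilon}

\title{Large deviations of the invariant measure in mean field models\\ with infinitely many limit sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the stationary empirical distribution of $N$ Markov chains on $r$ states with mean field interaction. It is known to satisfy a large deviation principle when the $\omega$-limit sets of the McKean-Vlasov equation fall into finitely many classes. We replace this hypothesis by the vanishing of a one-dimensional Hausdorff measure, and show that the dimension one is optimal. The new condition is automatic for $r\le3$, and for $r=4$ with $C^{1,1}$ rates. In the other direction, the large deviation principle can fail for every $r\ge4$, with $C^{r-3,\alpha}$ rates for any $\alpha<1$. For large $r$ it can fail with $C^\infty$ rates. The last example also yields a $C^\infty$ Lagrangian whose Mather quotient is not totally disconnected.
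\end{abstract}

\noindent\emph{Keywords:} Invariant measure, large deviations, Mather quotient, McKean-Vlasov equation, mean field limit, quasipotential.

\section{Introduction}

Models of wireless access, load balancing and epidemics often consist of $N$ particles, each moving among $r$ states at rates that depend on the empirical distribution $\mu_N(t)$ of all the particles. On bounded time intervals, $\mu_N$ follows the McKean-Vlasov equation when $N$ is large. That equation may have many $\omega$-limit sets, and the invariant measure $\wp^{(N)}$ of $\mu_N$ decides which of them the system prefers in the long run.

Borkar and Sundaresan \cite[Th.~2.2]{BS} proved a large deviation principle for $\wp^{(N)}$. Besides mild conditions on the rates, they assume that the $\omega$-limit sets lie in finitely many classes, within each of which the system moves at no cost. This is their assumption (\textbf{B}), which goes back to Freidlin and Wentzell \cite[Ch.~6]{FW}. It concerns the global dynamics of a nonlinear equation and is hard to check. Is it needed? We have three goals.
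\begin{enumerate}
\item Prove the large deviation principle, and identify the rate function, under a condition that allows infinitely many classes.
\item Find exactly the values of $r$ for which no condition on the dynamics is needed.
\item Decide whether smoothness of the rates can replace such a condition.
\end{enumerate}

The results of \cite{BS} have been extended to more general jumps over finite durations \cite{DRW}, to several types of particles \cite{DSZ}, and to mixing times \cite{YS}. The closest work to our first goal is that of Puhalskii \cite{Puh}, who identifies the rate function by balancing fluxes across cuts. We use his idea. His theorem assumes a locally finite set of equilibria, which on a compact space is finite. Recent work on diffusions \cite{GH} also assumes finitely many equilibria.

Our condition comes from weak KAM theory, where the space of classes is called the Mather quotient. Fathi, Figalli and Rifford \cite{FFR} showed that it has zero length in low dimensions, and we adapt their argument. The same condition is used in \cite{NYZ} for vanishing discount problems. Mather \cite{Mather} constructed finitely differentiable Lagrangians whose quotient is an interval, in the spirit of Whitney's arc \cite{Whitney}. He asked whether the quotient of a $C^\infty$ Lagrangian is always totally disconnected (see \cite[Sec.~1]{FFR}). Liu, Tran and Yu \cite{LTY} showed that vanishing viscosity limits need not exist for mechanical Hamiltonians. That is a related phenomenon for a different class of equations. We know of no earlier example in which the invariant measures of a fixed model of the present kind fail to satisfy a large deviation principle.

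The paper is organized as follows. Section~\ref{sec:model} states the results. Section~\ref{sec:balance} proves the large deviation principle. Section~\ref{sec:osc} constructs a fractal curve of equilibria and a drift that carries nearby points along it, in a direction that depends on their distance from the curve. The noise selects the distance, so the direction depends on $N$. This drift has only finitely many derivatives. In Section~\ref{sec:smooth} we reproduce it by a $C^\infty$ system with additional variables. Three technical lemmas are proved in Sections~\ref{sec:fold}--\ref{sec:realize}. The Appendix answers Mather's question.

\section{The model and main results}\label{sec:model}

Let $\mathcal Z=\{0,\dots,r-1\}$ with $r\ge2$, let $\MZ$ be the simplex of probability vectors on $\mathcal Z$, and let $\mathcal E$ be the set of allowed transitions. For $(i,j)\in\mathcal E$, the process $\mu_N$ jumps from $\xi$ to $\xi+(e_j-e_i)/N$ at rate $N\xi(i)\lambda_{i,j}(\xi)$. As in \cite{BS}, we always assume the following.
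\begin{itemize}
\item[(\textbf{A1})] The directed graph $(\mathcal Z,\mathcal E)$ is irreducible.
\item[(\textbf{A2})] The functions $\lambda_{i,j}$ are Lipschitz.
\item[(\textbf{A3})] The functions $\lambda_{i,j}$, $(i,j)\in\mathcal E$, are strictly positive on $\MZ$.
\end{itemize}
The McKean-Vlasov equation is $\dot\mu=b(\mu)$, where $b(\xi)=\sum_{\mathcal E}\xi(i)\lambda_{i,j}(\xi)(e_j-e_i)$. Write $\Psi_t$ for its flow and $\Omega$ for the closure of the union of its $\omega$-limit sets. With $\tau(u)=e^u-u-1$, put
\[
\mathcal L(\xi,v)=\sup_{\Phi\in\R^r}\Big\{(v-b(\xi))\cdot\Phi-\sum_{(i,j)\in\mathcal E}\xi(i)\lambda_{i,j}(\xi)\,\tau(\Phi(j)-\Phi(i))\Big\}.
\]
Let $S_T(\xi|\nu)$ be the infimum of the cost $\int_0^T\mathcal L(\mu,\dot\mu)\,dt$ over paths from $\nu$ to $\xi$. The quasipotential is $V(\xi|\nu)=\inf_TS_T(\xi|\nu)$, and
\[
\Delta(\nu,\xi)=V(\xi|\nu)+V(\nu|\xi)
\]
is a pseudometric. Points at $\Delta$-distance zero form a \emph{class}. Assumption (\textbf{B}) says that finitely many classes cover $\Omega$.

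We write $\mathcal H^a(\Omega)=0$ if $\Omega$ has countable covers for which the sum of the $a$th powers of the $\Delta$-diameters is arbitrarily small. Our assumption is:
\begin{itemize}
\item[(\textbf{C})] $\mathcal H^1(\Omega)=0$.
\end{itemize}
For a finite set $P\subset\Omega$ and $\nu\in P$, let $W_P(\nu)$ be the least weight of a spanning tree of $P$ directed towards $\nu$, where an edge $\nu'\to\nu''$ has weight $V(\nu''|\nu')$. Define
\[
s_P(\xi)=\min_{\nu\in P}\,[W_P(\nu)+V(\xi|\nu)]-\min_{\nu\in P}W_P(\nu).
\]

\begin{thm}\label{thm:ldp}
Assume {\em(\textbf{A1})--(\textbf{A3})} and {\em(\textbf{C})}. Then $(\wp^{(N)},N\ge1)$ satisfies the large deviation principle with speed $N$ and a continuous rate function $s$. If $P_n\subset\Omega$ are finite sets with $\sup_{\nu\in\Omega}\Delta(\nu,P_n)\to0$, then $s_{P_n}\to s$ uniformly.
\end{thm}

\begin{corollary}\label{cor:automatic}
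Assumption {\em(\textbf{C})} holds if countably many classes cover $\Omega$, if $r\le3$, or if $r=4$ and the rates are $C^{1,1}$.
\end{corollary}

We next state that some condition on the dynamics is needed.

\begin{thm}\label{thm:fail}
There are rates on the complete graph, satisfying {\em(\textbf{A1})--(\textbf{A3})}, for which $(\wp^{(N)},N\ge1)$ satisfies no large deviation principle with speed $N$. They can be chosen
\begin{itemize}
\item[(a)] of class $C^{r-3,\alpha}$, for any given $r\ge4$ and $\alpha\in(0,1)$;
\item[(b)] of class $C^\infty$, for any given $r\ge4\cdot10^5$.
\end{itemize}
In both cases there are disjoint nonempty open sets $U_+,U_-$, a constant $c>0$ and integers $N_k\to\infty$ such that, for large $k$ and $\sigma=(-1)^k$,
\begin{equation}\label{eq:oscillate}
\wp^{(N_k)}(U_{-\sigma})\le e^{-cN_k}\,\wp^{(N_k)}(U_\sigma).
\end{equation}
\end{thm}

\begin{Remarks}
1. Assumptions (\textbf{A1})--(\textbf{A3}) alone thus imply the large deviation principle if and only if $r\le3$. For $r=4$, regularity $C^{1,\alpha}$ suffices if and only if $\alpha=1$.

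2. The exponent $1$ in (\textbf{C}) cannot be increased. By Lemma~\ref{lem:size}, the examples in (a) with $r=4$ satisfy $\mathcal H^{3/(2+\alpha)}(\Omega)=0$.

3. Two questions remain open. We do not know whether the principle can fail for real analytic rates. The least $r$ for which it can fail with $C^\infty$ rates is at least $5$, and we have not tried to optimize the bound in (b).
\end{Remarks}

\section{Invariant measure: Balance across cuts}\label{sec:balance}

We use two results of \cite{BS}, both valid under (\textbf{A1})--(\textbf{A3}).
\begin{itemize}
\item[(F1)] \cite[Lemmas 3.2--3.4]{BS} The functions $S_T$ and $V$ are finite and continuous. There is a $C$ such that, for every $\eps>0$, we have $S_\eps(\xi|\nu)\le C\eps$ whenever $|\xi-\nu|$ is small enough.
\item[(F2)] \cite[Th.~3.4, Lemma 4.1]{BS} Every subsequence of $(\wp^{(N)})$ has a further subsequence that satisfies the large deviation principle. Its rate function $s$, which we call a \emph{limit rate function}, satisfies $s(\xi)=\inf_\nu[s(\nu)+S_T(\xi|\nu)]$ for all $T>0$. Along this subsequence, the stationary law of $(\mu_N(0),\mu_N(T))$ satisfies the principle with rate function $s(\nu)+S_T(\xi|\nu)$.
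\end{itemize}
In particular $s(\xi)\le s(\nu)+V(\xi|\nu)$, so $s$ is finite and continuous. We also need
\begin{equation}\label{eq:Lbounds}
h|v-b(\xi)|\le\mathcal L(\xi,v)+Ch^2\quad(0<h\le1),\qquad \mathcal L(\xi,v)\le C|v-b(\xi)|^2.
\end{equation}
The first bound follows by taking $|\Phi|=h$. The second holds for $\xi$ in a compact subset of the interior and tangent vectors $v$ close to $b(\xi)$. To see it, use (\textbf{A1}) to write $v-b(\xi)=\sum_{\mathcal E}c_{i,j}(e_j-e_i)$ with $|c_{i,j}|\le C|v-b(\xi)|$, and note that $cu-w\tau(u)\le c^2/w$ for $|c|\le w$.

\begin{lemma}\label{lem:omega}
(a) The set $\Omega$ lies in the interior of $\MZ$, and $\Psi_t\Omega=\Omega$. For $\nu\in\Omega$ and $t\ge0$ we have $\liminf_{T\to\infty}S_T(\nu|\Psi_t\nu)=0$. In particular, $\Delta(\nu,\Psi_t\nu)=0$.

(b) For every $\eps>0$, all large $T$ and all $\nu,\xi$,
\[
S_T(\xi|\nu)\ge\min_{z\in\Omega}\,[V(z|\nu)+V(\xi|z)]-\eps.
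\]
\end{lemma}

\begin{proof}
(a) Invariance is inherited from the $\omega$-limit sets, and $\Psi_1$ maps $\MZ$ into its interior by (\textbf{A1}) and (\textbf{A3}). There are arbitrarily long orbit segments that start and end arbitrarily close to $\nu$. Delete their first $t$ units of time and correct the endpoints using (F1).

(b) Fix $h>0$. By compactness there is a $T_1$ such that every orbit comes within $h/2$ of $\Omega$ by time $T_1$. By the first bound in \eqref{eq:Lbounds} and Gronwall's inequality, every path of duration $T_1$ that stays at distance at least $h$ from $\Omega$ costs at least some $c>0$. Also $S_T\le\max S_1$ for $T\ge1$. Hence, for large $T$, nearly optimal paths come within $h$ of $\Omega$. Now use the uniform continuity of $V$.
\end{proof}

A \emph{cut} is a partition of $\Omega$ into nonempty sets $\Omega_1,\Omega_2$ at positive $\Delta$-distance. Both sets are then compact. For a continuous $f$ on $\Omega$, put
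\[
I_f(\Omega_1,\Omega_2)=\min\{f(\nu)+V(\xi|\nu):\nu\in\Omega_1,\ \xi\in\Omega_2\}.
\]
Call $f$ \emph{balanced} if $\min f=0$, if $f(\xi)\le f(\nu)+V(\xi|\nu)$ on $\Omega$, and if $I_f(\Omega_1,\Omega_2)=I_f(\Omega_2,\Omega_1)$ for every cut. For finitely many equilibria, these are the equations of \cite{Puh}.

\begin{lemma}\label{lem:balanced}
Every limit rate function $s$ is balanced on $\Omega$ and satisfies
\begin{equation}\label{eq:extend}
s(\xi)=\min_{z\in\Omega}\,[s(z)+V(\xi|z)],\qquad\xi\in\MZ.
\end{equation}
\end{lemma}

\begin{proof}
Equation \eqref{eq:extend} follows from (F2) and Lemma~\ref{lem:omega}(b), and it gives $\min_\Omega s=0$. Suppose that a cut has $I_s(\Omega_1,\Omega_2)=I$ and $I_s(\Omega_2,\Omega_1)=I+2h$ with $h>0$. Let $V_i(\xi)=\min_{z\in\Omega_i}V(z|\xi)$. Following the flow shows that $\min(V_1,V_2)=0$ everywhere. Let $G=\{V_1<V_2+h\}$, an open set. In stationarity,
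\begin{equation}\label{eq:flux}
\mathbb P(\mu_N(0)\in G,\ \mu_N(T)\notin G)=\mathbb P(\mu_N(0)\notin G,\ \mu_N(T)\in G).
\end{equation}

Let $(\nu_1,\nu_2)\in\Omega_1\times\Omega_2$ attain $I$. Then $\nu_1\in G$. Since $s(\nu_2)\le I$ and $s(\nu_2)+V_1(\nu_2)\ge I+2h$, we have $\nu_2\notin\overline G$. By (F2) and Lemma~\ref{lem:omega}(a), there are arbitrarily large $T$ for which the left side of \eqref{eq:flux} decays at an exponential rate of at most $I+h/3$.

We claim that $s(\nu)+V(z|\nu)+V(\xi|z)\ge I+h$ whenever $\nu\notin G$, $\xi\in\overline G$ and $z\in\Omega$. If $z\in\Omega_2$, we use $V_1(\xi)\le h$ to bound the sum below by $s(z)+V_1(z)-h\ge I+h$. If $z\in\Omega_1$, write $s(\nu)=s(z')+V(\nu|z')$ with $z'\in\Omega$. When $z'\in\Omega_2$, the sum is at least $I+2h$. When $z'\in\Omega_1$, we use $V(z|\nu)\ge V_2(\nu)+h$ to bound it below by $s(z')+V_2(z')+h\ge I+h$. This proves the claim.

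By (F2) and Lemma~\ref{lem:omega}(b), the right side of \eqref{eq:flux} decays at a rate of at least $I+2h/3$ for all large $T$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:unique}
Under {\em(\textbf{C})} there is at most one balanced function.
\end{lemma}

\begin{proof}
Let $f,f'$ be balanced and $g=f-f'$. Then $|g(\xi)-g(\nu)|\le\Delta(\nu,\xi)$, so $g(\Omega)$ is a compact set of Lebesgue measure zero. If it is not a point, it has a gap $(a,a')$, and the sets $\Omega_1=\{g\le a\}$ and $\Omega_2=\{g\ge a'\}$ form a cut. But then
\[
I_f(\Omega_1,\Omega_2)\le I_{f'}(\Omega_1,\Omega_2)+a<I_{f'}(\Omega_2,\Omega_1)+a'\le I_f(\Omega_2,\Omega_1).
\]
So $g$ is constant, and it vanishes because $\min f=\min f'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ldp}]
By Lemmas \ref{lem:balanced} and \ref{lem:unique}, all limit rate functions equal one function $s$. The large deviation principle follows from (F2).

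Consider the Markov chain on $P_n$ that jumps from $\nu$ to $\xi$ at rate $e^{-\gamma V(\xi|\nu)}$. By the tree formula \cite[Ch.~6, Lemma 3.1]{FW}, its invariant law $\pi_\gamma$ satisfies $-\gamma^{-1}\log\pi_\gamma\to f_n:=W_{P_n}-\min W_{P_n}$ as $\gamma\to\infty$. Stationarity gives $|P_n|\,\pi_\gamma(\xi)\ge\pi_\gamma(\nu)e^{-\gamma V(\xi|\nu)}$. Hence $f_n(\xi)\le f_n(\nu)+V(\xi|\nu)$, and $s_{P_n}=f_n$ on $P_n$. Equality of the stationary fluxes shows that $I_{f_n}$ is symmetric on every partition of $P_n$ into two parts.

The functions $s_{P_n}$ are bounded and equicontinuous, and they satisfy \eqref{eq:extend}. For any cut, the sets $P_n\cap\Omega_i$ become $\Delta$-dense in $\Omega_i$. So every uniform limit point of $(s_{P_n})$ is balanced and satisfies \eqref{eq:extend}. It therefore equals $s$.
\end{proof}

The first case of Corollary~\ref{cor:automatic} is immediate. The other two follow from the next lemma, whose proof is adapted from \cite{FFR}.

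\begin{lemma}\label{lem:size}
We always have $\mathcal H^{(r-1)/2}(\Omega)=0$. If $r=4$ and the rates are $C^{1,\alpha}$ with $0<\alpha\le1$, then $\mathcal H^{3/(2+\alpha)}(\Omega)=0$.
\end{lemma}

\begin{proof}
Ferry's lemma \cite[App.~A]{FFR} states that if a pseudometric on $E\subset\R^n$ is bounded by $C|x-y|^p$ with $p>1$, then $\mathcal H^{n/p}(E)=0$ for that pseudometric.

Let $\nu,\xi\in\Omega$ be close, and write $\nu=\Psi_1\nu'$ with $\nu'\in\Omega$. By \eqref{eq:Lbounds}, the path $\Psi_t\nu'+t(\xi-\nu)$, $0\le t\le1$, costs at most $C|\xi-\nu|^2$. Since $\Delta(\nu,\nu')=0$, we get $\Delta(\nu,\xi)\le C|\xi-\nu|^2$ on $\Omega$. The first claim follows.

Let $r=4$. The same bound shows that $\Omega$ meets every $C^1$ surface in an $\mathcal H^1$-null set. Countably many discs transversal to the flow meet all nonconstant orbits in $\Omega$, and each such orbit lies in one class. The equilibria at which $Db\ne0$ also lie in countably many $C^1$ surfaces. Finally, let $\nu,\xi$ be nearby equilibria at which $Db=0$. On the segment between them, $|b|\le C|\xi-\nu|^{1+\alpha}$. Traversing it at speed $|\xi-\nu|^{1+\alpha}$ costs at most $C|\xi-\nu|^{2+\alpha}$. Apply Ferry's lemma again.
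\end{proof}

\section{Invariant measure: Oscillation}\label{sec:osc}

The outline of the proof of Theorem~\ref{thm:fail}(a) is the following.
\begin{itemize}
\item We realize an arbitrary vector field as the drift of a mean field model.
\item We build nested folded tubes, and a field $F$ that pushes inwards and along them.
\item For each $k$ we find a Lyapunov function for the system with $N_k$ particles. It shows that the system moves to $U_+$ or $U_-$ according to the parity of $k$.
\end{itemize}
From now on, $\chi$ is a fixed smooth nondecreasing function with $\chi=0$ on $(-\infty,1/2]$ and $\chi=1$ on $[1,\infty)$.

\subsection{Prescribing the drift}\label{sec:drift}

Identify $\{v\in\R^r:\sum_jv(j)=0\}$ isometrically with $\R^{r-1}$. Let $B$ be a Lipschitz vector field on this space with $B(X)=-X$ outside a ball. Let $\xi_0$ be the uniform distribution. For small $\iota>0$, put $X=(\xi-\xi_0)/\iota$ and
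\[
\lambda_{i,j}(\xi)=1/r+\iota\,(X+B(X))(j),\qquad i\ne j.
\]
We take $\iota$ so small that the simplex covers the ball and all rates are at least $1/(2r)$. The rates are as regular as $B$, and $b(\xi)=\iota B(X)$. In the new coordinates, the process $\mu_N$ becomes
\[
X_t=X_0+\int_0^tB(X_v)\,dv+M_t,
\]
where $M$ is a martingale. The jumps have size $O(1/N)$ and total rate at most $N$. The exponential martingale inequality therefore gives, from any initial state,
\begin{equation}\label{eq:noise}
\mathbb P\Big(\sup_{t\le T}|M_t|\ge\varrho\Big)\le Ce^{-cN\varrho^2/T},\qquad \varrho\le1\le T.
\end{equation}
The matrix $\Sigma=\iota^{-2}\sum\xi(i)\lambda_{i,j}(e_j-e_i)(e_j-e_i)^{\top}$ is uniformly positive definite on $\R^{r-1}$, because $\sum_j(v(j)-v(i))^2\ge|v|^2$ there.

Let $\mathcal A^{(N)}$ be the generator, and put $\mathsf H_\kappa u=(\kappa N)^{-1}e^{-\kappa Nu}\mathcal A^{(N)}e^{\kappa Nu}$ for $0<\kappa\le1$. For smooth $u$ with a given bound on its gradient, Taylor's formula gives
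\begin{equation}\label{eq:taylor}
\mathsf H_\kappa u\le B\cdot\nabla u+\frac{\operatorname{tr}(\Sigma\nabla^2u)}{2N}+C\big(\kappa|\nabla u|^2+N^{-2}|\nabla^3u|\big).
\end{equation}
The last two derivatives are maximized over a ball of radius $C/N$.

\begin{lemma}\label{lem:criterion}
Let $U_\pm$ be disjoint nonempty open sets. Suppose that for large $k$, with $N=N_k$ and $\sigma=(-1)^k$, there is a time $T$ such that $\mathbb P(X_T\in U_\sigma)\ge1-e^{-cN}$ from every state in $U_+\cup U_-$. Then \eqref{eq:oscillate} holds with a smaller $c$, and there is no large deviation principle.
\end{lemma}

\begin{proof}
Stationarity gives $\wp^{(N)}(U_\sigma)\ge(1-e^{-cN})\wp^{(N)}(U_+\cup U_-)$, which implies \eqref{eq:oscillate}. A rate function $s$ for the whole sequence would be finite and continuous by (F2). Then $N^{-1}\log\wp^{(N)}(U_\pm)$ would converge to $-\inf_{U_\pm}s$, contradicting \eqref{eq:oscillate}.
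\end{proof}

\subsection{Nested tubes}\label{sec:tubes}

Write points of $\R^d$ as $p=(p^1,p^\perp)$, and let $\mathcal T=\{|p^\perp|\le1\}$. The next lemma folds this cylinder into itself with bounded distortion.

\begin{lemma}\label{lem:fold}
For every $d\ge2$ there is a $C_0$ such that, for every large integer $L$, there is a $C^\infty$ diffeomorphism $\Theta$ of $\R^d$ with the following properties.
\begin{itemize}
\item $\Theta(p+L^de_1)=\Theta(p)+e_1$.
\item $\Theta(p)=(L^{-d}p^1,L^{-1}p^\perp)$ when $|p^\perp|\ge L/2$.
\item On $\mathcal T$, the singular values of $D\Theta$ lie in $[1/(C_0L),C_0/L]$.
\end{itemize}
\end{lemma}

\begin{proof}
See Section~\ref{sec:fold}.
\end{proof}

Fix $d\ge3$, $0<\beta<d-2$, and a rational $\eps>0$ with $10d\eps\le\min(1,d-2-\beta)$. Put $\eta=\eps/20$ and $m=d(1-3\eps)$. Take $L$ large, with $C_0\le L^\eta$. Let $J_0$ be a large even integer such that $\eps J_0$ is an integer. For $k\ge1$ put
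\[
J_k=J_{k-1}^8,\qquad n_k^\pm=2(1\pm\eps)J_k.
\]
Constants never depend on $k$, $n$ or $N$. Those in estimates that do not involve the noise are also independent of $J_0$.

Call a level $n\ge1$ \emph{straight} if $n_k^-<n\le n_k^+$ for some $k$. Let $\ell_0=1$. At straight levels put $\Theta_n(p)=p/L$ and $\ell_n=\ell_{n-1}/L$. At all other levels put $\Theta_n=\Theta$ and $\ell_n=\ell_{n-1}/L^d$. At most $3\eps n$ of the first $n$ levels are straight, so
\begin{equation}\label{eq:ell}
L^{-dn}\le\ell_n\le L^{-mn}.
\end{equation}
For $x\in\R^d$, let $p_0=x$ and define the following functions of $x$:
\[
p_n=\Theta_n^{-1}(p_{n-1}),\quad A_n=(Dp_n)^{-1}=D\Theta_1(p_1)\cdots D\Theta_n(p_n),\quad (q_n,y_n)=(\ell_np_n^1,L^{-n}p_n^\perp).
\]

We have $(q_{n+1},y_{n+1})=(q_n,y_n)$ if $n+1$ is straight or if $|p_n^\perp|\ge1/2$. If $|p_n^\perp|<1/2$, then $|y_{n+1}|<L^{-n}/2$. Periodicity gives $|q_{n+1}-q_n|\le C\ell_n$. Hence $(q_n,y_n)$ converges uniformly to a limit $(q,y)$. Put $\delta=|y|$. Then $(q,y)=(q_n,y_n)$ where $\delta\ge L^{-n}/2$, and $p_n\in\mathcal T$ exactly when $\delta\le L^{-n}$. Fix $R\ge16$ with $|q_n-x^1|\le R/16$ for all $n$.

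The map $p_n^{-1}$ is $L^{-(1-\eta)n}$-Lipschitz on $\mathcal T$. Hence the curves $s\mapsto p_n^{-1}(s/\ell_n,0)$ converge uniformly to a curve $\Gamma$ on which $\delta=0$ and $q=s$. Thus $q$ measures position along $\Gamma$, and $\delta$ measures distance from it.

Where $\delta\le L^{2-n}$, all but two of $p_1,\dots,p_n$ lie in $\mathcal T$. There the chain rule and induction on $j$ give
\begin{equation}\label{eq:derivatives}
|\nabla^jp_n|\le C_jL^{j(1+\eta)n}\quad(j\ge1),\qquad|\nabla^jA_n|\le C_jL^{(j(1+\eta)-1+\eta)n}\quad(j\ge0).
\end{equation}
Indeed, for $j\ge2$ and $p_n\in\mathcal T$ we have $|\nabla^jp_n|\le L^{1+\eta}|\nabla^jp_{n-1}|+C_jL^{j(1+\eta)n}$. The bound for $A_n$ then follows from the product rule.

Let $\varphi(s)=\chi(s)-\chi(s/L)$. It is supported in $[1/2,L]$, and $\sum_{n\ge0}\varphi(L^n\delta)=1$ for $0<\delta\le1$. Note that $\varphi(L^n\delta)=\varphi(|p_n^\perp|)$. Let $\sigma_n=(-1)^k$ for $J_k\le n<J_{k+1}$, and $\sigma_n=1$ for $n<J_0$. Define
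\begin{equation}\label{eq:F}
F=\sum_{n\ge0}F_n,\qquad F_n=\delta^\beta\,\varphi(|p_n^\perp|)\,A_n\begin{pmatrix}\sigma_nR-x^1\\-p_n^\perp\end{pmatrix}.
\end{equation}
We work on the cylinder $O=\{|x^1|\le5R,\ |x^\perp|\le1\}$. There $|F|\le C\delta^{\beta+1-\eta}$, and where $\delta>0$,
\begin{equation}\label{eq:action}
F\cdot\nabla\delta=-\delta^{\beta+1},\qquad F\cdot\nabla q=\delta^\beta\sum_n\varphi(L^n\delta)\,\ell_n\,(\sigma_nR-x^1).
\end{equation}
By \eqref{eq:derivatives}, the $C^j$ norm of $F_n$ on a bounded set is at most $C_jL^{(j(1+\eta)-\beta-1+\eta)n}$. By interpolation, $F$ has H\"older regularity of every order below
\begin{equation}\label{eq:regularity}
(\beta+1-\eta)/(1+\eta).
\end{equation}

\subsection{A Lyapunov function}

For a constant $K$ chosen below, let $u_\pm=K\delta^m+(q\mp R)^2$. Given $k$, put
\[
\sigma=(-1)^k,\qquad\delta_*=L^{-2J_k},\qquad N=N_k=\lceil\delta_*^{-\beta-2}\rceil,\qquad\bar\delta=\max(\delta,\delta_*).
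\]
Consider any model of Section~\ref{sec:drift} with $r-1\ge d$. Let $x$ consist of the first $d$ coordinates of $X$, and write the drift of $x$ as $F(x)+e(X)$.

\begin{lemma}\label{lem:lyapunov}
There are constants $K\ge9R^2$ and $c_1,C_1>0$, independent of $J_0$ and of the model, and smooth functions $u_k(x)$, with the following properties.
\begin{itemize}
\item[(a)] $u_k-u_\sigma\to0$ uniformly on bounded sets, and $|\nabla u_k|\le C_1\bar\delta^{\,d-2}$ on $O$.
\item[(b)] For each model there is a $\kappa>0$ such that, for large $k$,
\[
\mathsf H_\kappa u_k\le e\cdot\nabla u_k-2c_1\bar\delta^{\,\beta+d}\quad\text{whenever }x\in O\text{ and }u_k(x)\ge R^2/50.
\]
\item[(c)] The functions $u_\pm$ are $C^1$. On $O$ they satisfy $|\nabla u_\pm|\le C_1\delta^{d-2}$, $|\nabla u_\pm|^2\le C_1\delta^{\beta+d}$ and $F\cdot\nabla u_\pm\le-2c_1\delta^{\beta+d}$.
\end{itemize}
\end{lemma}

\begin{proof}
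See Section~\ref{sec:lyapunov}.
\end{proof}

The open sets $O_\pm=\{u_\pm<R^2/4\}$ are disjoint, and both meet $\Gamma$. On $O_+\cup O_-$ we have $u_\pm\le6.5R^2$. Moreover, $\{u_\pm<9R^2\}\subset O$.

\begin{lemma}\label{lem:transport}
Let $T=N^d$ and $x_0\in O_+\cup O_-$. Let $T'$ be the minimum of $T$ and the exit time of $x$ from $O$. For large $k$, the following holds outside an event of probability at most $e^{-cN}$. If
\begin{equation}\label{eq:error}
C_1\int_s^t|e|\,\bar\delta^{\,d-2}\,dv\le1+c_1\int_s^t\bar\delta^{\,\beta+d}\,dv\qquad\text{for all }s\le t\le T',
\end{equation}
then $T'=T$ and $x_T\in O_\sigma$.
\end{lemma}

\begin{proof}
For a stopping time $s$, let $D_{s,t}=u_k(x_t)-u_k(x_s)-\int_s^t\mathsf H_\kappa u_k\,dv$. The process $\exp(\kappa ND_{s,t})$, $t\ge s$, is a martingale of mean one. Apply the maximal inequality at $s=0$ and at each jump time in $[0,T]$. The expected number of these jumps is at most $NT$. So, outside an event of probability at most $(1+NT)e^{-\kappa N}$, we have $D_{s,t}\le1$ for all these $s$ and all $t\ge s$.

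If $u_k\ge R^2/50$ on $[s,T')$ for such an $s$, then Lemma~\ref{lem:lyapunov} and \eqref{eq:error} give
\begin{equation}\label{eq:descent}
u_k(x_{T'})\le u_k(x_s)+2-c_1\delta_*^{\beta+d}(T'-s).
\end{equation}
Suppose that this applies with $s=0$. Then $u_k(x_{T'})<8R^2$, so $x_{T'}\in O$ and $T'=T$. But $\delta_*^{\beta+d}T\to\infty$ and $u_k$ is bounded below, which contradicts \eqref{eq:descent}.

So $u_k$ falls below $R^2/50$ before time $T'$. Either it is below that level at time $T'$, or \eqref{eq:descent} applies from its last upward crossing of the level. In both cases $u_k(x_{T'})\le R^2/50+3$. Hence $x_{T'}\in O_\sigma$ and $T'=T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fail}(a)]
Take $d=r-1$. Choose $\beta$ so close to $d-2$ that \eqref{eq:regularity} exceeds $r-3+\alpha$. Using a smooth cutoff, let $B=F$ near $O$ and $B(X)=-X$ outside a ball. Then $e=0$ on $O$, so \eqref{eq:error} holds. Apply Lemmas \ref{lem:transport} and \ref{lem:criterion} with $U_\pm=O_\pm$.
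\end{proof}

\section{Invariant measure: Smooth rates}\label{sec:smooth}

Take $d=203$, $\beta=200$ and $Q=d^2+2d+3$. We add a clock $\theta\in\mathbb T^2=\R^2/\mathbb Z^2$ and a variable $w$ made of four blocks in $\R^{2Q}$. Write $\|w\|$ for the largest norm of a block. The next lemma gives a smooth system that reproduces $F$. The duration and the precision that it requires are fixed powers of the scale $L^{-n}$.

\begin{lemma}\label{lem:realize}
For large $J_0$ there are a vector $\vartheta\in\R^2$ and $C^\infty$ maps $Y(\theta,x,w)\in\R^{8Q}$ and $\tilde F(\theta,x,w)\in\R^d$ with the following properties for $x\in O$.
\begin{itemize}
\item[(a)] In each block, $Y\cdot w\le-|w|^2$ when $|w|\ge1/2$.
\item[(b)] $|\tilde F(\theta,x,w)-F(x)|\le CL^{-\beta J_1}$.
\item[(c)] Let $n\ge J_1$. Suppose that a path $(\theta_t,x_t,w_t)$, $-L^n\le t\le0$, has $x_t\in O$, $\|w_t\|\le2$ and
\[
|x_t-x_0|+|\theta_t-\theta_0-t\vartheta|+\Big|w_t-w_0-\int_0^tY(\theta_v,x_v,w_v)\,dv\Big|\le L^{-14n}.
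\]
Then $|\tilde F(\theta_0,x_0,w_0)-F(x_0)|\le C\big(L^{-J_1}\delta(x_0)^{\beta+2}+L^{-\beta n}\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
See Section~\ref{sec:realize}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fail}(b)]
\emph{Step 1: The model.} Let $X=(x,z_1,z_2,w)$ with $z_i\in\mathbb C$, and put $\theta_i=\arg z_i/2\pi$. On the region
\[
\mathcal R=\{x\in O,\ 1/2\le|z_i|\le2,\ \|w\|\le2\},
\]
let $B$ be the vector field
\[
\dot x=\tilde F(\theta,x,w),\qquad\dot z_i=(2\pi\sqrt{-1}\,\vartheta_i+1-|z_i|^2)z_i,\qquad\dot w=Y(\theta,x,w).
\]
Extend it smoothly so that $B(X)=-X$ outside a ball. The dimension is $d+4+8Q<4\cdot10^5-1$. Give each remaining coordinate $X'$ the drift $-X'$. Section~\ref{sec:drift} still applies, since $X+B(X)$ remains bounded. Let
\[
U_\pm=\{x\in O_\pm,\ 3/4<|z_i|<5/4,\ \|w\|<1\},
\]
and start the process in $U_+\cup U_-$. By Lemmas \ref{lem:criterion} and \ref{lem:transport}, it suffices to control $(z,w)$ and to verify \eqref{eq:error} with probability at least $1-e^{-cN}$.

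\emph{Step 2: The noise.} For $J_1\le n\le6J_k$, call an interval $[iL^n,(i+1)L^n]$ \emph{$n$-noisy} if $M$ oscillates on it by more than $L^{-16n}$. By \eqref{eq:noise}, this has conditional probability at most $C\exp(-cNL^{-33n})$ given the past. So the probability that at least $L^{33n}$ of these intervals meeting $[0,T]$ are $n$-noisy is at most
\[
\big(C(T+1)\big)^{L^{33n}}e^{-cN}\le e^{-cN/2}.
\]
Here we used $L^{33n}\le\delta_*^{-99}\le\sqrt N$. We discard these events for all $n$ in the range.

By \eqref{eq:noise}, we may also assume that $M$ oscillates by less than a fixed small constant on every unit interval in $[0,T]$. The radial drifts of $z_i$ and $w$, and Gronwall's inequality on unit intervals, then keep $X$ in $\mathcal R$ before time $T'$. If $T'=T$, they also ensure that $(z_T,w_T)$ satisfies the inequalities defining $U_\pm$.

\emph{Step 3: The error.} Call a time $t<T'$ \emph{$n$-quiet} if $t\ge L^n$, the window $[t-L^n,t]$ meets no $n$-noisy interval, and the integral of $|\tilde F|$ over the window is at most $L^{-16n}$. On such a window, $z_v-(M_v-M_t)$ solves the equation for $z$ up to an error $CL^{-16n}$, where $M$ stands for its $z$-components. So $\theta$ deviates from uniform rotation by at most $CL^{-15n}$, and Lemma~\ref{lem:realize}(c) applies at time $t$.

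Consider the smallest $n$, if any, for which $t$ is not $n$-quiet. Parts (b) and (c) of that lemma give
\begin{equation}\label{eq:pointwise}
|e|\le C\big(L^{-J_1}\delta^{\beta+2}+\delta_*^{3\beta}+e^+\big),\qquad e^+(t)=\sum_{n=J_1}^{6J_k}L^{-\beta n}\,\mathbf 1\{t\text{ is not $n$-quiet}\}.
\end{equation}
If $\int|\tilde F|>L^{-16n}$ over a window, then $\int|\tilde F|^3>L^{-50n}$ over it, by H\"older's inequality. By Fubini's theorem and Step 2, the times in $[s,t]$ that are not $n$-quiet therefore have measure at most
\[
L^n+2L^{34n}+L^{51n}\int_s^t|\tilde F|^3.
\]
Moreover $|\tilde F|^3\le C(\bar\delta^{\,3\beta}+e^+)$ by \eqref{eq:pointwise}. Summing over $n$, we get
\[
\int_s^te^+\le CL^{-J_1}\Big(1+\int_s^t\bar\delta^{\,3\beta}+\int_s^te^+\Big).
\]
For large $J_0$, the last term can be absorbed into the left side. Since $3\beta\ge\beta+d+1$, we conclude from \eqref{eq:pointwise} that
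\[
\int_s^t|e|\,\bar\delta^{\,d-2}\le CL^{-J_1}\Big(1+\int_s^t\bar\delta^{\,\beta+d}\Big).
\]
The constants $C$, $c_1$ and $C_1$ do not depend on $J_0$. So \eqref{eq:error} holds if $J_0$ was chosen large enough.
\end{proof}

\section{Proof of Lemma \ref{lem:fold}}\label{sec:fold}

We first fold a planar strip. Put $c=1/(4d)$. Place circles of radius $1/8$ at the points $(j,cL/2)$ and $(j+\frac12,-cL/2)$, $j\in\mathbb Z$. Pass a curve over the upper circles and under the lower ones along their common tangents, and smooth the junctions. The result is the graph of a smooth function of period $1$. Its length $\ell$ per period lies in $[cL,L]$. Its curvature is bounded and its strands are separated, uniformly in $L$.

Let $\gamma$ be its parametrization by arc length and $\mathbf n$ its unit normal. For a small absolute constant $\varrho$, the map
\[
(s,y)\mapsto\gamma(\ell s)+\varrho y\,\mathbf n(\ell s),\qquad|y|\le2,
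\]
is an orientation preserving embedding of a closed annulus in $(\R/\mathbb Z)\times(-cL,cL)$. Its core is a graph, and so is isotopic to $\{y=0\}$. By uniqueness of tubular neighborhoods and isotopy extension \cite[Chs.~4, 8]{Hirsch}, the embedding is the restriction of $g_1$ for some compactly supported smooth isotopy $(g_u)_{0\le u\le1}$ starting at the identity. Lift $g_u$ to the plane. For $|y|\le2$, the singular values of the derivative of $(s,y)\mapsto g_1(s/L,y)$ lie in $[1/C,C]$, where $C$ depends only on $d$.

For $2\le i\le d$, let $G_i$ act on the coordinates $(p^1,p^i)$ by $g_u$, where
\[
u=\prod_{j\ne1,i}\big(1-\chi(|p^j|/(2cL))\big).
\]
This is a diffeomorphism of $\R^d$. It commutes with translation by $e_1$, and it is the identity for $|p^\perp|\ge L/2$. Put $f_i(p)=G_i(p^1/L,p^\perp)$ and $\Theta=L^{-1}f_d\circ\dots\circ f_2$. The first two properties follow at once.

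If we start in $\mathcal T$, then $f_i$ is applied at a point with $|p^i|\le1$ and $|p^j|<cL$ for all $j\ge2$. Near such a point, $f_i$ is the product of the planar map and the identity. This gives the third property with $C_0=C^{d-1}$. \qed

\section{Proof of Lemma \ref{lem:lyapunov}}\label{sec:lyapunov}

Put $\ell(\delta)=\ell_n$ for $L^{-n-1}<\delta\le L^{-n}$. By \eqref{eq:ell}, $\delta^d\le\ell(\delta)\le C\delta^m$. The choice of $\eps$ gives
\begin{equation}\label{eq:exponents}
m-3\eta\ge d-1,\qquad2(m-1-\eta)\ge\beta+d.
\end{equation}

We begin with (c). By \eqref{eq:derivatives}, $q_n\to q$ and $\delta^m\chi(L^n\delta)\to\delta^m$ in $C^1$, and $|\nabla u_\pm|\le C\delta^{m-1-\eta}$. By \eqref{eq:action}, for large $K$,
\begin{equation}\label{eq:outer}
F\cdot\nabla u_\pm\le(C-Km)\delta^{\beta+m}\le-\delta^{\beta+d}.
\end{equation}
Together with \eqref{eq:exponents}, this proves (c).

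Let $(\hat q,\hat y)$ be the common value of $(q_n,y_n)$ for $n_k^-\le n\le n_k^+$, and note that $L^{-n_k^\pm}=\delta_*^{1\pm\eps}$. The functions $\hat q,\hat y$ are smooth. They equal $q,y$ where $\delta\ge\delta_*^{1+\eps}/2$, and elsewhere $|\hat y|<\delta_*^{1+\eps}/2$. Put $\ell_*=\ell(\delta_*)$. For $\delta_*^{1+\eps}\le\delta\le\delta_*^{1-\eps}$ the levels are straight, so $\ell(\delta)$ is comparable to $\ell_*\delta/\delta_*$.

Fix a smooth $g$ with $g(s)=2-s$ for $s\le1$ and $g(s)=0$ for $s\ge4$. Define
\[
u_k=K\delta^m\chi(\delta/\sqrt{\delta_*})+(\hat q-\sigma R)^2+\ell_*\delta_*^{\eps/2}\,g(|\hat y|^2/\delta_*^2).
\]
The last term accounts for the noise pushing the process away from $\Gamma$. From \eqref{eq:derivatives} we obtain, for $j=1,2,3$,
\begin{equation}\label{eq:ukbounds}
|\nabla^j\hat q|\le C\ell(\bar\delta)\bar\delta^{-j(1+\eta)},\qquad|\nabla^j\hat y|\le C\bar\delta^{\,1-j(1+\eta)},\qquad|\nabla^ju_k|\le C\bar\delta^{\,m-j(1+\eta)}.
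\end{equation}
Part (a) follows. Where $\delta\le\delta_*^{1-\eps}$, we may use the level $n_k^-$, for which $\ell_{n_k^-}=\ell_*\delta_*^{-\eps}$. Then \eqref{eq:derivatives} and the singular value bounds of Lemma~\ref{lem:fold} give
\begin{equation}\label{eq:straight}
|\nabla^2(\hat q-\sigma R)^2|\le C\ell_*\delta_*^{-2+\eps-2\eta},\qquad|\nabla^2\hat y|\le C\delta_*^{-1+\eps-2\eta},\qquad|\nabla\hat y|\ge\delta_*^{\eta}.
\end{equation}

We turn to (b). On a ball of radius $C/N$, the function $\bar\delta$ varies by a factor $1+o(1)$. By \eqref{eq:exponents} and \eqref{eq:ukbounds}, the last term of \eqref{eq:taylor} is therefore at most $(C\kappa+o(1))\bar\delta^{\,\beta+d}$. It remains to show that
\[
F\cdot\nabla u_k+\mathcal D\le-3c_1\bar\delta^{\,\beta+d},\qquad\text{where }\mathcal D=\operatorname{tr}(\Sigma\nabla^2u_k)/(2N).
\]

For $\delta_*^{1+\eps}\le\delta\le\sqrt{\delta_*}$, all levels that contribute to \eqref{eq:action} lie in $[J_k,J_{k+1})$, so that $\sigma_n=\sigma$. In this range, the condition $u_k\ge R^2/50$ forces $|q-\sigma R|\ge R/8\ge2|q-x^1|$ for large $k$. Hence
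\begin{equation}\label{eq:gain}
F\cdot\nabla(\hat q-\sigma R)^2\le-c\,\delta^\beta\ell(\delta),
\end{equation}
with $c$ independent of the model. The first term of $u_k$ is nondecreasing in $\delta$, so its contribution to $F\cdot\nabla u_k$ is nonpositive. We now distinguish four ranges.

\emph{Range 1: $\delta\ge\sqrt{\delta_*}/2$.} Here $|\mathcal D|\le C\delta_*^{\beta+2}\delta^{m-2-2\eta}=o(\delta^{\beta+d})$. Use \eqref{eq:outer} if $\delta\ge\sqrt{\delta_*}$, and \eqref{eq:gain} otherwise.

\emph{Range 2: $\delta_*^{1-\eps}\le\delta\le\sqrt{\delta_*}/2$.} Only the second term of $u_k$ is present. By \eqref{eq:ukbounds},
\[
|\mathcal D|\le C\delta^\beta\ell(\delta)\,(\delta_*/\delta)^{\beta+2}\delta^{-2\eta}\le C\delta_*^{2\eps-2\eta}\,\delta^\beta\ell(\delta).
\]
This is negligible in comparison with \eqref{eq:gain}.

\emph{Range 3: $\delta_*\le\delta\le\delta_*^{1-\eps}$.} By \eqref{eq:straight}, the second term contributes at most $C\ell_*\delta_*^{\beta+\eps-2\eta}$ to $\mathcal D$. By \eqref{eq:action} and \eqref{eq:ukbounds}, the third term contributes at most $C\ell_*\delta_*^{\beta+\eps/2-2\eta}$ to $F\cdot\nabla u_k+\mathcal D$. Both are negligible in comparison with \eqref{eq:gain}.

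\emph{Range 4: $\delta\le\delta_*$.} By \eqref{eq:straight} and positive definiteness of $\Sigma$,
\[
\operatorname{tr}(\Sigma\nabla^2|\hat y|^2)\ge c\delta_*^{2\eta}-C\delta_*^{\eps-2\eta}.
\]
Using \eqref{eq:straight} again and $\eta=\eps/20$, we find for large $k$ that
\begin{equation}\label{eq:core}
\mathcal D\le-c\,\ell_*\delta_*^{\beta+\eps/2+2\eta}.
\end{equation}
If $\delta\ge\delta_*^{1+\eps}$, the third term contributes $2\ell_*\delta_*^{\eps/2}\delta^\beta(\delta/\delta_*)^2$ to $F\cdot\nabla u_k$. This is outweighed by \eqref{eq:gain}, so $F\cdot\nabla u_k\le0$. If $\delta\le\delta_*^{1+\eps}$, then
\[
|F|\,|\nabla u_k|\le C\delta_*^{(1+\eps)(\beta+1-\eta)}\,\ell_*\delta_*^{-1-\eta}\le C\ell_*\delta_*^{\beta+\eps-3\eta},
\]
which is negligible in comparison with \eqref{eq:core}. Finally, $\ell_*=\delta_*^\eps\ell_{n_k^-}\ge\delta_*^{d-2\eps}$. So the right side of \eqref{eq:core} is below $-2\delta_*^{\beta+d}$ for large $k$. This proves (b), with $c_1$ independent of the model. \qed

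\section{Proof of Lemma \ref{lem:realize}}\label{sec:realize}

We first express the part of $F$ that comes from the levels in $[J_k,J_{k+1})$ as the result of an iteration. We then carry out all these iterations in the same finite-dimensional space. Iterating a map by a flow on two registers is a device of Branicky \cite{Branicky}. Undoing a computation to restore its workspace is due to Bennett \cite{Bennett}. The successive conjugations with a Liouville frequency follow Anosov and Katok \cite{AK}.

\subsection{Evaluation by iteration}

Let $F^{(k)}=\sum_{J_k\le n<J_{k+1}}F_n$.

\begin{lemma}\label{lem:iterate}
There are smooth maps $E_{k,j}(x,\zeta)$, $0\le j\le J_{k+1}$, from $\R^d\times\R^Q$ to the unit ball of $\R^Q$, with derivatives of each order bounded uniformly in $k$ and $j$, and with $E_{k,0}$ independent of $\zeta$. There is also a smooth compactly supported $\Pi:\R^Q\to\R^d$. They have the following property. If $x\in O$, $n\ge J_k$, $n'=\min(n,J_{k+1})$ and
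\begin{equation}\label{eq:pseudo}
|\zeta_j-E_{k,j}(x,\zeta_{j-1})|\le L^{-10n'},\qquad0\le j\le J_{k+1},
\end{equation}
then
\[
\big|L^{-\beta J_k}\Pi(\zeta_{J_{k+1}})-F^{(k)}(x)\big|\le CL^{-J_k}\delta(x)^{\beta+2}+CL^{-\beta n}\,\mathbf 1\{n<J_{k+1}\}.
\]
\end{lemma}

\begin{proof}
The register is $\zeta=(\omega,f,s,G)$. The exact value of its first part at step $j$ is
\[
\omega_j=\big(1-\chi(|p_j^\perp|/L^2)\big)\,\big(e^{2\pi\sqrt{-1}\,p_j^1},\ p_j^\perp,\ c_0A_j\big),
\]
where $c_0>0$ is a small constant. Thus $\omega_j=0$ when $\delta\ge L^{2-j}$. Given $\omega=(z,v,A)$, put $p=\Theta_j^{-1}(\arg z/2\pi,v)$ and update $\omega$ to
\[
\chi(2|z|)\big(1-\chi(|p^\perp|/L^2)\big)\,\big(e^{2\pi\sqrt{-1}\,p^1},\ p^\perp,\ A\,D\Theta_j(p)\big).
\]
By periodicity this map is well defined and smooth. It vanishes if $|z|\le1/4$ or $|v|\ge L$. One of these two conditions holds at $\omega_{j-1}$ whenever $|p_{j-1}^\perp|>L^2/2$. Hence the map takes $\omega_{j-1}$ to $\omega_j$ in all cases.

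The other parts start at zero. Write $\varphi_j=\varphi(|p_j^\perp|)$. For $J_k-1\le j\le J_{k+1}$, add $\varphi_j$ to $f$ and $L^{J_k-j}|p_j^\perp|\varphi_j$ to $s$. For $J_k\le j<J_{k+1}$, add $\varphi_jA_j(\sigma_jR-x^1,-p_j^\perp)$ to $G$. These increments are smooth functions of $(x,\omega_j)$, because $\varphi_j=\chi(2|z|)\varphi(|v|)$ at $\omega_j$.

At the end of the exact iteration, $s=L^{J_k}\delta f$, and $f=1$ wherever $G\ne0$. So the function $\Pi=\chi(f)s^\beta G$ satisfies $L^{-\beta J_k}\Pi=F^{(k)}(x)$. Also, $f=0$ if $\delta\le L^{-J_{k+1}}/2$.

All exact values lie in a fixed bounded set. Before and after each update, we apply a smooth bounded truncation to each coordinate. We choose it to be the identity on a large interval and never to increase absolute values. We cut off $\Pi$ outside a larger set. A fixed rescaling, which we suppress, puts the values in the unit ball. This defines $E_{k,j}$ and $\Pi$.

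We now bound the errors. If $p_j\in\mathcal T$, the derivative of the update of $\omega$ at $\omega_{j-1}$ is block triangular. Its diagonal blocks have norms at most $2\pi L^{1+\eta}$ and $1$, and the remaining block has norm $O(c_0)$. So the update is $L^2$-Lipschitz on a ball of fixed radius about $\omega_{j-1}$. At most three steps have $p_j\notin\mathcal T$ and $\omega_{j-1}\ne0$, and near $0$ the update vanishes. Under \eqref{eq:pseudo}, the error in $\omega_j$ is therefore at most $CL^{2j-10n'}$ for $j\le n'$. If $\omega_{n'}=0$, it is at most $CL^{-10n'}$ afterwards. Note also that $J_{k+1}\le L^{n'}$.

Suppose first that $n\ge J_{k+1}$ or $\delta\ge L^{2-n}$. Then the final errors in $f$, $s$ and $G$ are at most $CL^{-7n'}$. If $\delta\le L^{-n'}/2$, then $n'=J_{k+1}$, the computed $f$ is below $1/2$, and both the computed and the exact outputs vanish. Otherwise they differ by at most $C\delta^{\beta-1}L^{-7n'}\le CL^{-J_k}\delta^{\beta+2}$.

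Suppose next that $n<J_{k+1}$ and $\delta<L^{2-n}$. The computed $s$ satisfies
\[
L^{-J_k}|s|\le\delta+CL^{-7n}+C\sum_{j>n}L^{-j}\le CL^{-n}.
\]
So both outputs are at most $CL^{-\beta n}$ in norm.
\end{proof}

\subsection{The vector field}

\emph{The clock.} Put $\vartheta=(\sum_{i\ge1}L^{-J_i},1)$. The phase
\[
\psi_k(\theta)=L^{J_{k-1}}\Big(\theta_1-\theta_2\sum_{1\le i<k}L^{-J_i}\Big)\in\R/\mathbb Z
\]
is well defined on $\mathbb T^2$. When $\dot\theta=\vartheta$, it advances at a constant speed $\gamma_k\in[L^{-J_k},L^{-J_k/2}]$.

\emph{One stage.} Let $a_k=L^{-\sqrt{J_k}}$. Write $v=(v^0,v^1)\in\R^{2Q}$, with superscripts read modulo $2$. Divide $[1/16,1/8]$ into $J_{k+1}+1$ equal intervals, numbered from $0$. Inside the $j$th interval place a rescaled copy $g_j\ge0$ of a fixed bump function, with integral $12J_{k+1}\log L$. For $\psi$ in this interval, let $Z_k(\psi,x,v)$ be the field that moves only $v^j$, with velocity
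\[
g_j(\psi)\big(1-\chi(|v|/(4a_k))\big)\big(a_kE_{k,j}(x,v^{j-1}/a_k)-v^j\big).
\]
On $[15/16,1]$ put $Z_k(\psi)=-Z_k(17/16-\psi)$, and at all other phases put $Z_k=0$.

Let $h_k(\psi,x)$ be the flow of $Z_k$ from phase $0$ to phase $\psi$, with $x$ fixed. The last interval undoes the first, so $h_k$ is a smooth periodic family of diffeomorphisms. It is the identity when $\psi\in[0,1/16]$, and also on $\{|v|\ge4a_k\}$.

To reset the registers, we use the radial fields
\[
W_k(\psi,v)=-J_k\,\tilde g(\psi)\chi(|v|/a_k)\,v,\qquad W_0(v)=-\chi(2|v|)\,v,
\]
where $\tilde g\ge0$ is a bump function of integral one supported in $(0,1/16)$.

\emph{All stages.} The four blocks of $w$ are indexed by a parity and a shift $c\in\{0,1/2\}$. A block uses only the stages $k\ge1$ of its parity, and evaluates $Z_k$, $h_k$ and $W_k$ at the phase $\psi_k(\theta)+c$. Within a block, sums and compositions run over those stages only. Let $H_k(\theta,x)$ be the identity for $k=1,2$, and let $H_{k+2}=H_k\circ h_k$. In each block, define
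\[
Y=W_0+\sum_k\gamma_k\,(H_k)_*(Z_k+W_k),
\]
where $(H_k)_*$ is the push forward in the variable $v$, with $\theta$ and $x$ fixed.

Choose a smooth $\varpi\ge0$ on $\R/\mathbb Z$, supported in $(1/8,7/8)$, with $\varpi(\psi)+\varpi(\psi+1/2)=1$. Let $v_{k,c}$ be the result of applying $H_k^{-1}$ to the block with the parity of $k$ and the shift $c$. Define
\[
\tilde F=\sum_{n<J_1}F_n(x)+\sum_{k\ge1}\sum_c\varpi(\psi_k+c)\,L^{-\beta J_k}\,\Pi(v_{k,c}^0/a_k).
\]

\emph{Smoothness.} The field $Z_k$ is $CJ_{k+1}^2$-Lipschitz in $v$, and its derivatives of order $j$ are at most $(J_{k+1}/a_k)^{C_j}$. By Gronwall's inequality, the derivatives of order $j$ of $h_k^{\pm1}$ are at most $\exp(C_jJ_{k+1}^2)$. The map $H_k$ involves only stages up to $k-2$, and $J_{k-1}^2=J_k^{1/4}$. Hence, in all the variables $(\theta,x,v)$,
\begin{equation}\label{eq:H}
|\nabla^jH_k^{\pm1}|\le\exp(C_jJ_k^{1/4}),\qquad j\ge1.
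\end{equation}
This is the reason for separating the parities. On bounded sets, the $k$th terms of $Y$ and $\tilde F$ therefore have $C^j$ norm at most $L^{-J_k/2}\exp(C_j\sqrt{J_k})$. Both series converge in $C^\infty$, and $Y$ is Lipschitz on $\{\|w\|\le3\}$ uniformly in large $J_0$.

Property (a) holds because on $\{|w|\ge1/2\}$ all $H_k$ are the identity and all $Z_k$ vanish. Property (b) holds because $\Pi$ is bounded and $|F^{(k)}|\le CL^{-\beta J_k}$.

\subsection{Verification of property (c)}

Put $\bar w_t=w_0+\int_0^tY\,dv$, with $Y$ evaluated along the given path. Then $\bar w$ solves the equation $\dot{\bar w}=Y(\theta_0+t\vartheta,x_0,\bar w)$ up to an error $CL^{-14n}$.

Fix a stage with $J_k\le n$, and a block for which $\varpi(\psi_k(\theta_0)+c)\ne0$. The current period of this phase began after time $-L^n$, since $1/\gamma_k\le L^n$. In this block let $v_t=H_k^{-1}(\theta_0+t\vartheta,x_0)\,\bar w_t$.

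Consider the successive changes of variable $h_i^{-1}$, $i<k$. Each cancels the term $\gamma_iZ_i$. It leaves $W_i$ unchanged, because $h_i$ is the identity whenever $W_i$ acts. It also leaves the earlier radial fields unchanged, because they vanish on $\{|v|\le4a_i\}$. Using the phase $\psi$ of stage $k$ as time, we obtain
\[
\frac{dv}{d\psi}=Z_k+W_k+\gamma_k^{-1}\Big(W_0+\sum_{i<k}\gamma_iW_i\Big)+\text{error}.
\]
The error consists of the perturbation above and the stages $i\ge k+2$. By \eqref{eq:H}, its norm is at most
\[
L^{J_k}\exp(CJ_k^{1/4})\big(CL^{-14n}+L^{-J_{k+2}/4}\big)\le\varrho:=L^{-12n'},\qquad n'=\min(n,J_{k+1}).
\]
The earlier radial fields point inwards and vanish on $\{|v|\le4a_k\}$.

At phase $0$ we have $|v|\le3$. At phase $1/16$ we therefore have $|v|\le a_k+3e^{-J_k}+\varrho\le1.1a_k$. Afterwards each register is drawn only towards points of norm at most $a_k$. So $|v|\le2a_k$ up to time $0$, and the cutoff in $Z_k$ equals one.

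Let $a_k\zeta_j$ be the value of $v^j$ at the end of the $j$th interval. During that interval, $v^{j-1}$ moves by at most $\varrho$. Solving the linear equation for $v^j$ gives
\[
|\zeta_j-E_{k,j}(x_0,\zeta_{j-1})|\le3L^{-12J_{k+1}}+C\varrho/a_k.
\]
Between phase $1/8$ and time $0$, the registers move by at most $\varrho$. Since $J_{k+1}$ is even, \eqref{eq:pseudo} holds with $\zeta_{J_{k+1}}$ replaced by $v^0_{k,c}/a_k$.

Apply Lemma~\ref{lem:iterate} to each stage with $J_k\le n$, and average over the two shifts. Each stage with $J_k>n$ contributes at most $CL^{-\beta J_k}$ to $|\tilde F-F|$. Summing over $k$ proves (c). \qed

\appendix
\section{The Mather quotient}

For a smooth vector field $B$ on a flat torus, consider the Tonelli Lagrangian $\frac12|\dot X-B(X)|^2$, whose critical value is zero. Let $h(X,X')$ be the lower limit, as $T\to\infty$, of the least action from $X$ to $X'$ in time $T$. This function is continuous. The projected Aubry set $\{X:h(X,X)=0\}$ contains all recurrent points of $B$. The Mather quotient is the metric space obtained from it using the pseudometric $h(X,X')+h(X',X)$; see \cite[Sec.~1]{FFR}.

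\begin{thm}
There is a $C^\infty$ vector field on a torus for which the Mather quotient is not totally disconnected.
\end{thm}

\begin{proof}
Place the region $\mathcal R$ of Section~\ref{sec:smooth} in a large flat torus of dimension $d+4+8Q$, and extend $B$ smoothly.

By \eqref{eq:H}, $|H_{k+2}(0)-H_k(0)|\le4a_k\exp(CJ_k^{1/4})$. So in each block $H_k(\theta,x)(0)$ converges uniformly. The limits form a continuous function $w(\theta,x)$ with $\|w\|<1$. For fixed $x$, the path $H_{k+2}(\theta+t\vartheta,x)(0)$ solves the equation for $w$ truncated after stage $k$. Hence $w(\theta+t\vartheta,x)$ solves the full equation. If $x\in\Gamma\cap O$, then Lemma~\ref{lem:realize}(c) with $n\to\infty$ shows that $\tilde F=0$ along this solution. Thus
\[
\{(x,z,w(\theta,x)):x\in\Gamma,\ |q(x)|\le R,\ |z_1|=|z_2|=1\}
\]
is a union of invariant tori with linear flows. It is a connected set of recurrent points, and it meets both $U_+$ and $U_-$. It remains to show that the action needed to pass from $U_+$ to $U_-$ is bounded away from zero.

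Consider a path $\dot X=B(X)+\dot M$ of any duration, starting in $U_+$, with $\int|\dot M|^2$ smaller than a small constant. An $n$-noisy interval contributes at least $L^{-33n}$ to this integral. So the conclusions of Step 2 of Section~\ref{sec:smooth} hold for every $k$. Step 3 then gives \eqref{eq:error} up to the exit of $x$ from $O$, and letting $k\to\infty$ replaces $\bar\delta$ by $\delta$. By Lemma~\ref{lem:lyapunov}(c), we have $\dot M\cdot\nabla u_+\le c_1\delta^{\beta+d}+C|\dot M|^2$, and therefore
\[
u_+(x_t)\le u_+(x_0)+1+C\int|\dot M|^2\le R^2/4+2.
\]
So $x$ never leaves $O$, and the path never reaches $U_-$.
\end{proof}

\end{document}
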